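# A twisted Hilbert space without the approximation property on which every compact operator is approximable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a separable superreflexive Banach space $X$ that fails the approximation property, although every compact operator on $X$ is a norm limit of finite-rank operators. This answers Problem 1.e.9 of Lindenstrauss and Tzafriri in the negative. The space is an extension of $\ell_2$ by $\ell_2$. The construction also shows that the algebra of compact operators modulo approximable operators can have any finite dimension.

## 1. Introduction

Write $\mathcal L(X,Y)$ and $\mathcal K(X,Y)$ for the bounded and the compact operators. Write $\mathcal A(X,Y)$ for the approximable operators, that is, the norm closure of the finite-rank operators. Grothendieck proved that $X$ has the approximation property (AP) if and only if $\mathcal K(Y,X)=\mathcal A(Y,X)$ for every Banach space $Y$. A long-standing question asks whether it is enough to take $Y=X$.

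**Problem** ([LT, Problem 1.e.9], [C, Problem 2.7]; see also [TW1]). Does $\mathcal K(X)=\mathcal A(X)$ imply that $X$ has the AP?

### Previous results

The answer is positive for spaces with the compact approximation property [TW1, Proposition 3.1]. The best results I know towards a counterexample concern operators between two different spaces.

- John [J] proved that every compact operator from Pisier's space [P] to its dual is nuclear.
- Tylli and Wirzenius [TW2, Theorem 2.2], combining results of Kwapień, Maurey and John, proved that $\mathcal K(X,Y)=\mathcal A(X,Y)$ if $X$ has type 2 and $Y$ has cotype 2.
- Wirzenius [W, Theorem 3.2] proved the same equality if $X^*$ has cotype 2 and $Y$ is a subspace of a cotype 2 space with the AP.

When $Y=X$, the hypotheses of the last two results force $X$ to be isomorphic to a Hilbert space.

Following questions of Dales, Tylli and Wirzenius [TW1] studied the size of $\mathcal K(X)/\mathcal A(X)$ and showed that it is infinite-dimensional for several classes of spaces. I know of no earlier example where it is nonzero and finite-dimensional.

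### New results

A *twisted Hilbert space* is a Banach space $X$ with a closed subspace $H$ such that both $H$ and $X/H$ are isomorphic to Hilbert spaces. Such spaces are superreflexive [ELP].

**Theorem 1.** *Over either scalar field, there is a separable twisted Hilbert space $X$ that fails the AP and satisfies $\mathcal K(X)=\mathcal A(X)$.*

To my knowledge, this is also the first twisted Hilbert space shown to fail the AP.

**Theorem 2.** *Over either scalar field and for every $d\ge1$, there is a separable twisted Hilbert space $Y$ with $\dim\mathcal K(Y)/\mathcal A(Y)=d$. There is also one for which $\mathcal K(Y)/\mathcal A(Y)$ is isomorphic to the algebra of strictly upper triangular $d\times d$ matrices.*

Both theorems follow from a description of all bounded operators between the members of a family of spaces. Let $\mathcal P(X,Y)$ be the space of pointwise limits of bounded sequences of finite-rank operators.

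**Theorem 3.** *There are real separable twisted Hilbert spaces $X_\rho$, $\frac12\le\rho\le1$, and operators $J_{\rho',\rho}:X_\rho\to X_{\rho'}$ for $\rho'\le\rho$, with the following properties.*

1. *$J_{\rho,\rho}$ is the identity, $J_{\rho'',\rho'}J_{\rho',\rho}=J_{\rho'',\rho}$, and $J_{\rho',\rho}$ is compact if $\rho'<\rho$.*
2. *If $\rho'\le\rho$, then $J_{\rho',\rho}\notin\mathcal P(X_\rho,X_{\rho'})$ and $\mathcal L(X_\rho,X_{\rho'})=\mathbb RJ_{\rho',\rho}\oplus\mathcal P(X_\rho,X_{\rho'})$.*
3. *If $\rho'>\rho$, then $\mathcal L(X_\rho,X_{\rho'})=\mathcal P(X_\rho,X_{\rho'})$.*
4. *$\mathcal K(X_\rho)\subset\mathcal P(X_\rho)$.*

### Method

The starting point is the idea behind [W, Theorem 3.2]. One proves a structure theorem for all *bounded* operators, and then uses John's convexity argument to turn pointwise approximation of a compact operator into norm approximation. In [W] the structure theorem is Pisier's factorization through Hilbert space. For operators on a single space, the identity must be an exception. We build a space in which it is essentially the only one.

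We attach finite-dimensional twisted sums, called links, to a Hilbert space $H=\bigoplus H_k$. There are two kinds of links.

- *Marks* force every operator to act almost as a scalar $\lambda_k$ on most vectors of a fixed orthonormal system in $H_k$.
- *Bridges* tie $\lambda_k$ to $\lambda_{k+1}$, which destroys the AP. Nevertheless, once the scalar is subtracted, the operator can be truncated at a bridge with a uniform norm bound.

The links are variants of the Kalton–Peck map [KP], and Lemma 5(e) uses the dyadic argument of [ELP]. Passing an averaged trace from level to level is Enflo's idea [E]. Placing different pieces at widely separated scales is familiar from constructions such as [S]. Controlling endomorphisms by distinguished subspaces goes back at least to [B]. We use property (T) as Margulis did to construct expanders.

### Conventions and quoted results

Hilbert norms are written $|\cdot|$, and $\operatorname{Av}$ denotes an average over a finite set. The $r_i$ are independent random signs, and $\|\cdot\|_{L_2}$ refers to them. The notation $A\lesssim B$ means $A\le CB$ with an absolute constant $C$. Besides textbook facts, we use two results.

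**(G)** A separable reflexive space with the AP has the metric approximation property [LT, Theorem 1.e.15]. In particular, its identity belongs to $\mathcal P$.

**(T)** Let $\Sigma$ be the generating set of $SL_3(\mathbb Z)$ consisting of the identity and the six elementary matrices $I+E_{ab}$, $a\ne b$. For every orthogonal representation $\pi$ of $SL_3(\mathbb Z)$ and every vector $\xi$, there is an invariant vector $\xi_0$ with
$$|\xi-\xi_0|\lesssim\max_{g\in\Sigma}|\pi(g)\xi-\xi|.$$
This is Kazhdan's property (T) for $SL_3(\mathbb Z)$; see [BHV, Chapter 1].

## 2. Theorem 3 implies Theorems 1 and 2

The following argument is due to Kalton [K] and John [J].

**Lemma 4.** *If $X$ is reflexive, then $\mathcal K(X,Y)\cap\mathcal P(X,Y)=\mathcal A(X,Y)$.*

*Proof.* Give $B_X$ the weak topology and $B_{Y^*}$ the weak-star topology. Sending $T$ to the function $(x,y^*)\mapsto y^*(Tx)$ embeds $\mathcal K(X,Y)$ isometrically in $C(B_X\times B_{Y^*})$.

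Suppose a bounded sequence of finite-rank operators converges pointwise to a compact operator $T$. By dominated convergence, it converges weakly in $\mathcal K(X,Y)$. Mazur's theorem gives $T\in\mathcal A(X,Y)$. The reverse inclusion is clear. ∎

Assume Theorem 3. By part 2 and (G), $X_\rho$ fails the AP. By part 4 and Lemma 4, $\mathcal K(X_\rho)=\mathcal A(X_\rho)$. This proves Theorem 1 over $\mathbb R$.

More generally, Theorem 3 and Lemma 4 show that $\mathcal K(X_\rho,X_{\rho'})/\mathcal A(X_\rho,X_{\rho'})$ is zero if $\rho'\ge\rho$. If $\rho'<\rho$, it is one-dimensional and spanned by the class of $J_{\rho',\rho}$.

Writing operators on direct sums as matrices, we see that $Y=X_1\oplus(X_{1/2})^d$ gives dimension $d$. If $\rho_1<\dots<\rho_d$, then by part 1 the space $Y=X_{\rho_1}\oplus\dots\oplus X_{\rho_d}$ gives the strictly upper triangular matrices. This proves Theorem 2 over $\mathbb R$.

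For complex scalars, complexify the spaces. An operator between complexifications has the form $T_1+iT_2$ with real $T_1,T_2$. It belongs to $\mathcal K$, $\mathcal A$ or $\mathcal P$ exactly when both $T_1$ and $T_2$ do, so the conclusions persist.

The rest of the paper proves Theorem 3. Scalars are real from now on.

## 3. Links

For an integer $m\ge2$, put
$$s=s(m)=4^{m^2},\qquad \psi(t)=\frac1m\log_2^+\big(\sqrt s\,|t|\big)\quad(|t|\le1).$$
Then $0\le\psi\le m$, $\psi(1)=m$, and $\psi(t)=0$ for $|t|\le s^{-1/2}$.

A *link of height $m$* into a Hilbert space $H$ consists of a finite-dimensional Euclidean space, called its *domain*, and a finite family of triples $(v_i,h_i,c_i)_{i\in I}$ such that:

- the $v_i$ are unit vectors in the domain, with $|\langle v_i,v_j\rangle|\le1/(2s)$ for $i\ne j$;
- the $h_i$ are orthonormal in $H$;
- the weights $c_i$ lie in $[\frac12,1]$.

For $x$ in the domain and $y\in H$, define
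$$\Omega x=\sum_i c_i\,\psi\Big(\frac{\langle x,v_i\rangle}{|x|}\Big)\langle x,v_i\rangle h_i,\qquad
\Omega^\flat y=\sum_i c_i\,\psi\Big(\frac{\langle y,h_i\rangle}{|y|}\Big)\langle y,h_i\rangle v_i,$$
with $\Omega0=0$ and $\Omega^\flat0=0$. These maps are nonlinear, but they commute with multiplication by real scalars.

**Lemma 5.** *Every link has the following properties.*

(a) $|\Omega x|\le2m|x|$.

(b) $|\langle\Omega x,y\rangle-\langle x,\Omega^\flat y\rangle|\le\frac3m|x||y|$.

(c) $|\Omega(\sum_jx_j)-\sum_j\Omega x_j|\le\frac6m\sum_j|x_j|$ *for all finite sums.*

(d) $\Omega v_i=mc_ih_i$ *and* $\Omega^\flat h_i=mc_iv_i$. *If $S\subset I$ has $s$ elements, then for every choice of signs the vectors $x=\sum_Sr_iv_i$ and $y=\sum_Sr_ih_i$ satisfy*
$$|x|+|\Omega x|\le3\sqrt s,\qquad\Omega^\flat y=0.$$

(e) *For any $2^l$ vectors $x_j$ in the domain,*
$$\Big\|\Omega\Big(\sum_jr_jx_j\Big)-\sum_jr_j\Omega x_j\Big\|_{L_2}\le9\min\Big(m,\frac lm\Big)\Big(\sum_j|x_j|^2\Big)^{1/2}.$$

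*Proof.* Let $|x|=1$, $a_i=\langle x,v_i\rangle$ and $I_x=\{i:|a_i|>s^{-1/2}\}$. The Gram matrix of $(v_i)_{i\in I_x}$ has norm at most $1+\#I_x/(2s)$. Hence
$$\frac{\#I_x}s\le\sum_{i\in I_x}a_i^2\le1+\frac{\#I_x}{2s}.$$
It follows that $\#I_x\le2s$ and
$$\sum_{i\in I_x}a_i^2\le2.\tag{1}$$
This proves (a).

For (b), let also $|y|=1$, and put $b_i=\langle y,h_i\rangle$. For nonzero $a,b$ we have $|\psi(a)-\psi(b)|\le\frac1m\big|\log_2|a/b|\big|$. Since $t\log_2(1/t)\le1$ on $(0,1]$,
$$|a_ib_i|\,|\psi(a_i)-\psi(b_i)|\le\frac1m\max(a_i^2,b_i^2).$$
The left side vanishes if $|a_i|$ and $|b_i|$ are both at most $s^{-1/2}$. It is therefore always at most $\frac1m(a_i^2\mathbf 1_{I_x}(i)+b_i^2)$. Summing over $i$ and using (1) proves (b).

For (c), pair the difference with a unit vector $y$ and apply (b) to each term. The terms involving $\Omega^\flat y$ cancel.

The equalities in (d) follow directly from the definitions. For $x=\sum_Sr_iv_i$, we have $s/2\le|x|^2\le3s/2$ and $|\langle x,v_j\rangle|\le3/2$ for every $j\in I$. Thus $\psi(\langle x,v_j\rangle/|x|)\le2/m\le1$. By (1), $|\Omega x|\le\sqrt2\,|x|$, which gives the inequality in (d).

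For (e), call the difference $\Delta$ and put $\xi=(\sum|x_j|^2)^{1/2}$. Part (a) and orthogonality of the signs give $\|\Delta\|_{L_2}\le4m\xi$.

We prove $\|\Delta\|_{L_2}\le9l\xi/m$ by induction on $l$. For $l=0$ we have $\Delta=0$. For $l\geq1$, split the vectors into two halves, with signed sums $y',y''$ and differences $\Delta',\Delta''$. Then
$$\Delta=\Delta'+\Delta''+\big(\Omega(y'+y'')-\Omega y'-\Omega y''\big).$$
The variables $\Delta'$ and $\Delta''$ are independent and odd in the signs, so they are orthogonal in $L_2$. By induction their sum has norm at most $9(l-1)\xi/m$. By (c), the last term has norm at most $6\sqrt2\,\xi/m\le9\xi/m$. ∎

## 4. The spaces

### Parameters

Let $\mu(j)=2^{4^j}$, so that $\mu(j+1)=\mu(j)^4$. Put
$$m_k=\mu(2k),\qquad s_k=s(m_k),\qquad m_{k,t}=\mu(2s_k+2t-1)\quad(1\le t\le9).$$
All the numbers $m_k$ and $m_{k,t}$ are distinct, and $m_{k,t}\ge s_k^4$.

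Let $p_1=101$, and let $p_{k+1}$ be the least prime exceeding $2^{\sqrt{p_k}}$. Let $\Pi_k$ be the set of points of the projective plane over $\mathbb F_{p_k}$, and put $n_k=\#\Pi_k=p_k^2+p_k+1$. The group $SL_3(\mathbb Z)$ maps onto $SL_3(\mathbb F_{p_k})$, so it acts doubly transitively on $\Pi_k$. Bertrand's postulate gives
$$4^{\sqrt{p_k}}\le n_{k+1}\le12\cdot4^{\sqrt{p_k}}.\tag{2}$$

For large $k$ we have $p_{k+2}\ge2^{p_k}$. Thus $n_k$ eventually exceeds every fixed iterate of the function $k\mapsto2^k$. On the other hand, $s(m_{k,9})$ is eventually bounded by one such iterate. Hence, for all large $k$,
$$n_k\ge s(m_{k,9})\ge16s_k^4.\tag{3}$$

**Lemma 6.** *For all large $k$, there are vectors $w_j\in\ell_2(\Pi_k)$, indexed by $j\in\Pi_{k+1}$ and with all coordinates equal to $\pm n_k^{-1/2}$, such that $|\langle w_j,w_l\rangle|\le n_k^{-1/4}$ for $j\ne l$ and*
$$\Big|\operatorname{Av}_j\langle Dw_j,w_j\rangle-\frac{\operatorname{tr}D}{n_k}\Big|\le\frac{\|D\|}{n_k}\tag{4}$$
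*for every operator $D$ on $\ell_2(\Pi_k)$.*

*Proof.* Write $n=n_k$ and $N=n_{k+1}$. Choose all the signs independently at random. By Hoeffding's inequality, the condition on inner products fails with probability at most $N^2e^{-\sqrt n/2}$.

The matrix $V=n\operatorname{Av}_j(w_jw_j^{\mathsf T})-I$ has zero diagonal. Each other entry is an average of $N$ independent signs. Thus $\mathbb E\|V\|_{HS}^2\le n^2/N$, and $\|V\|>1/n$ has probability at most $n^4/N$.

By (2), both probabilities tend to zero. Finally, the left side of (4) equals $|\operatorname{tr}(DV)|/n$, which is at most $\|D\|\|V\|$. ∎

Fix $k_0\ge2$ so that (3) and Lemma 6 hold for $k\ge k_0$, and fix the vectors $w_j$ for each such $k$. From now on, all levels $k$ satisfy $k\ge k_0$.

### Marks and bridges

Let $(u_i)$ denote the standard basis of $\ell_2(\Pi_k)$. Put
$$H_k=\ell_2(\Pi_k)\oplus_2\ell_2(\Pi_k),\qquad e_{k,i}=(u_i,0),\qquad f_{k,i}=(0,u_i).$$
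Let $H$ be the Hilbert sum of the $H_k$.

Fix $\rho\in[\frac12,1]$. There are ten links of *level* $k$. Each has its own copy of $\ell_2(\Pi_k)$ as its domain.

**The nine marks** have heights $m_{k,1},\dots,m_{k,9}$. Each is indexed by $\Pi_k$ and has $v_i=u_i$ and $c_i=1$. Their orthonormal families $(h_i)$ are
$$(e_{k,i})_i,\qquad(f_{k,i})_i,\qquad\Big(\frac{e_{k,i}+f_{k,gi}}{\sqrt2}\Big)_i\quad(g\in\Sigma).$$

**The bridge** has height $m_k$. Its triples form a lower half and an upper half:
$$(u_i,e_{k,i},1)_{i\in\Pi_k}\qquad\text{and}\qquad(w_j,e_{k+1,j},\rho)_{j\in\Pi_{k+1}}.$$
This is a link because $n_k^{-1/4}\le1/(2s_k)$ by (3).

For a link $b$, write $G_b$, $\Omega_b$ and $m(b)$ for its domain, map and height. Let $G$ be the Hilbert sum of all the $G_b$, and let $G^0$ be their algebraic sum. For $x=(x_b)\in G^0$, put
$$\Omega x=\sum_b\Omega_bx_b.$$
Since $\sum_b1/m(b)<1/6$, Lemma 5(c) gives
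$$\Big|\Omega\Big(\sum_jx_j\Big)-\sum_j\Omega x_j\Big|\le\sum_j|x_j|\qquad(x_j\in G^0).\tag{5}$$

### The norm

On the vector space $X^0=H\oplus G^0$, define
$$\sigma(x)=\Omega x+x,\qquad q(h+x)=x,\qquad\varphi(h+x)=h-\Omega x\qquad(h\in H,\ x\in G^0).$$
Set
$$\|z\|=\inf\Big\{|h|+\sum_j|x_j|:\ z=h+\sum_j\sigma(x_j)\Big\},\tag{6}$$
where the sums are finite. From (5) and the identity $z=\varphi(z)+\sigma(qz)$, we obtain
$$\max\big(|\varphi(z)|,|qz|\big)\le\|z\|\le|\varphi(z)|+|qz|.\tag{7}$$
Thus (6) is a norm. Let $X_\rho$ be the completion of $X^0$.

By (7),
$$\|h\|=|h|,\qquad\|\sigma(x)\|=|x|,\qquad\operatorname{dist}(z,H)=|qz|.$$
So $H$ embeds isometrically in $X_\rho$, and $q$ extends to a map that identifies $X_\rho/H$ with $G$. Therefore $X_\rho$ is a separable twisted Hilbert space. The algebraic span $X^{00}$ of all the $H_k$ and $G_b$ is dense in it.

The next lemma says that, at the scale of one link, all the other links have a small effect.

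**Lemma 7.** *Let $a$ be a link of height $m$, and let $s=s(m)$. Given $z_1,\dots,z_s\in X^0$, put*
$$\Delta_b=\Omega_b\Big(\sum_ir_i(qz_i)_b\Big)-\sum_ir_i\Omega_b\big((qz_i)_b\big),\qquad\xi=\Big(\sum_i|qz_i|^2\Big)^{1/2}.$$
*Then*
$$\varphi\Big(\sum_ir_iz_i\Big)=\sum_ir_i\varphi(z_i)-\Delta_a-\Theta,\qquad\text{where }\ \|\Theta\|_{L_2}\lesssim m^{1/4}\xi.$$

*Proof.* The identity holds with $\Theta=\sum_{b\ne a}\Delta_b$. Apply Lemma 5(e) with $l=2m^2$. Since the heights are distinct values of $\mu$,
$$\|\Theta\|_{L_2}\le9\xi\Big(\sum_{m(b)<m}m(b)+\sum_{m(b)>m}\frac{2m^2}{m(b)}\Big)\le9\xi\big(2m^{1/4}+4m^{-2}\big).\qquad∎$$

## 5. Every operator is almost scalar at each level

For the rest of the paper, fix $\rho,\rho'\in[\frac12,1]$. The spaces $X_\rho$ and $X_{\rho'}$ are built from the same $H$, the same $G$ and the same marks. Only the upper weights of the bridges differ.

**Lemma 8.** *Let $T:X_\rho\to X_{\rho'}$ have norm at most one. Let $a$ be a mark of height $m$ with orthonormal family $(h_i)$, and let $L=\operatorname{span}\{h_i\}$. Then*
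$$\operatorname{Av}_i\operatorname{dist}(Th_i,L)^2\lesssim1/m.$$

*Proof.* Put $s=s(m)$. We first prove type and cotype estimates for $s$ vectors in $X_{\rho'}/L$.

Work in $X_{\rho'}$, and let $d(z)=\operatorname{dist}(z,L)$. Let $Q$ be the orthogonal projection of $H$ onto $L^\perp$. For $z\in X^0$, put
$$\Phi(z)=(Q\varphi(z),qz)\in H\oplus_2G.$$
Since $\varphi(z-h)=\varphi(z)-h$ for $h\in H$, (7) shows that $d(z)$ and $|\Phi(z)|$ agree within a factor $\sqrt2$.

For $z_1,\dots,z_s\in X^0$, set
$$\alpha=\Big\|\Phi\Big(\sum r_iz_i\Big)\Big\|_{L_2},\qquad\beta=\Big\|\sum r_i\Phi(z_i)\Big\|_{L_2}=\Big(\sum|\Phi(z_i)|^2\Big)^{1/2}.$$
The map $\Omega_a$ takes values in $L$, so $Q\Delta_a=0$. Lemma 7 gives $|\alpha-\beta|\lesssim m^{1/4}\xi$. The second coordinate of $\Phi$ shows that $\xi\le\min(\alpha,\beta)$. Consequently
$$m^{-1/4}\Big(\sum d(z_i)^2\Big)^{1/2}\lesssim\Big\|d\Big(\sum r_iz_i\Big)\Big\|_{L_2}\lesssim m^{1/4}\Big(\sum d(z_i)^2\Big)^{1/2}.\tag{8}$$
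By density, (8) holds for any $s$ vectors in $X_{\rho'}$.

Now let $S$ be an $s$-element subset of the index set of $a$. Such subsets exist by (3). In $X_\rho$ we have $\sigma(v_i)=mh_i+v_i$, so
$$m\sum_Sr_iTh_i=\sum_Sr_iT\sigma(v_i)-T\Big(\sum_Sr_iv_i\Big).$$
Here $\|T\sigma(v_i)\|\le1$. The last term has norm at most $3\sqrt s$, by (7) and Lemma 5(d). Apply the lower estimate in (8) to the left side, and the upper estimate to the first sum on the right. This gives
$$m^{3/4}\Big(\sum_Sd(Th_i)^2\Big)^{1/2}\lesssim m^{1/4}\sqrt s.$$
Square this inequality and average over $S$. ∎

**Proposition 9.** *For every $T\in\mathcal L(X_\rho,X_{\rho'})$ and every $k$, there is a scalar $\lambda_k=\lambda_k(T)$ such that $|\lambda_k|\lesssim\|T\|$ and*
$$\Big(\operatorname{Av}_{i\in\Pi_k}\|Te_{k,i}-\lambda_ke_{k,i}\|^2\Big)^{1/2}\lesssim s_k^{-2}\|T\|.\tag{9}$$

*Proof.* Assume $\|T\|=1$, and omit $k$ from $e_{k,i}$ and $f_{k,i}$. For families indexed by $\Pi_k$, write $y_i\approx y_i'$ if $\operatorname{Av}_i\|y_i-y_i'\|^2\lesssim s_k^{-4}$. Recall that every mark of level $k$ has height at least $s_k^4$.

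Apply Lemma 8 to the first two marks. Choosing matrices column by column, we obtain operators $A,A'$ on $\ell_2(\Pi_k)$ with
$$Te_i\approx(Au_i,0),\qquad Tf_i\approx(0,A'u_i).$$

Let $\pi_g$ be the permutation matrix given by $\pi_gu_i=u_{gi}$. For $g\in\Sigma$, it follows that
$$T(e_i+f_{gi})\approx(Au_i,A'\pi_gu_i).$$
The orthonormal family of the mark belonging to $g$ spans the graph of $\pi_g$. By Lemma 8, we therefore also have $T(e_i+f_{gi})\approx(y_i,\pi_gy_i)$ for some vectors $y_i$. Comparing the two expressions gives $\pi_gAu_i\approx A'\pi_gu_i$.

Taking $g$ to be the identity gives $Au_i\approx A'u_i$. Hence, in the normalized Hilbert–Schmidt norm $\|A\|_2=(\operatorname{Av}_i|Au_i|^2)^{1/2}$,
$$\|\pi_gA\pi_g^{-1}-A\|_2\lesssim s_k^{-2}\qquad(g\in\Sigma).$$

Apply (T) to the conjugation representation. There is a matrix $A_0$ that commutes with every $\pi_g$ and satisfies $\|A-A_0\|_2\lesssim s_k^{-2}$. By double transitivity, the entries of $A_0$ are constant on the diagonal and constant off it. Thus
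$$Te_i\approx\lambda e_i+y\tag{10}$$
for a scalar $\lambda$ and a vector $y\in H_k$, both independent of $i$.

Put $\bar e=\operatorname{Av}_ie_i$. Then
$$\lambda^2(1-1/n_k)=\operatorname{Av}_i|\lambda(e_i-\bar e)|^2\le\operatorname{Av}_i|\lambda e_i+y|^2\lesssim1,$$
so $|\lambda|\lesssim1$. Also $|\bar e|=n_k^{-1/2}\le s_k^{-2}$. Averaging (10) gives
$$|y|\lesssim s_k^{-2}+\|T\bar e-\lambda\bar e\|\lesssim s_k^{-2}.$$
Hence $Te_i\approx\lambda e_i$, as required. ∎

## 6. Comparing consecutive levels

**Proposition 10.** *The scalars in Proposition 9 satisfy*
$$|\rho\lambda_{k+1}-\rho'\lambda_k|\lesssim m_k^{-3/4}\|T\|.$$

*Proof.* Assume $\|T\|=1$. Let $a$ be the bridge of level $k$, and put $m=m_k$ and $s=s_k$. Define a linear operator $D$ on $G_a$ by $Dx=(qTx)_a$. By (7) and Lemma 5(a), $\|D\|\le1+2m$.

Consider either half of the bridge, with vectors $(v_i,h_i)_{i\in I}$. Let $c$ and $c'$ be its weights in $X_\rho$ and $X_{\rho'}$. Put $\lambda=\lambda_k$ for the lower half and $\lambda=\lambda_{k+1}$ for the upper half. We claim that
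$$\big|c\lambda-c'\operatorname{Av}_{i\in I}\langle Dv_i,v_i\rangle\big|\lesssim m^{-3/4}.\tag{11}$$

*Step 1: an inequality in $X_{\rho'}$.* Let $S\subset I$ have $s$ elements. Given $z_i\in X_{\rho'}$ for $i\in S$ and a scalar $\nu$, put
$$M=\max_i\|z_i\|,\qquad W=\sum_Sr_i(z_i-\nu h_i).$$
We show that
$$\big|\nu-mc'\operatorname{Av}_{i\in S}\langle qz_i,v_i\rangle\big|\lesssim m^{1/4}M+s^{-1/2}\|W\|_{L_2}.\tag{12}$$

By continuity we may assume $z_i\in X^0$. Put $y=\sum_Sr_ih_i$ and $x_i=(qz_i)_a$. Lemma 7, applied in $X_{\rho'}$, gives
$$\varphi(W)=\sum_Sr_i\varphi(z_i)-\Delta_a-\Theta-\nu y.$$
Together with (7), this yields
$$\|\nu y+\Delta_a\|_{L_2}\lesssim m^{1/4}\sqrt s\,M+\|W\|_{L_2}.\tag{13}$$
On the other hand,
$$\mathbb E\langle\nu y+\Delta_a,y\rangle=\nu s+\mathbb E\Big\langle\Omega_a\Big(\sum_Sr_ix_i\Big),y\Big\rangle-\sum_S\langle\Omega_ax_i,h_i\rangle.$$

We use parts (b) and (d) of Lemma 5. Since $\Omega_a^\flat y=0$, the middle term has modulus at most $3sM/m$. Since $\Omega_a^\flat h_i=mc'v_i$, the last sum differs from $mc'\sum_S\langle x_i,v_i\rangle$ by at most $3sM/m$. Finally, $|y|=\sqrt s$, so the left side has modulus at most $\sqrt s\,\|\nu y+\Delta_a\|_{L_2}$. Dividing by $s$ and using (13) proves (12).

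*Step 2: proof of (11).* Write $Th_i=\lambda h_i+\varepsilon_i$. By (9), $\operatorname{Av}_{i\in I}\|\varepsilon_i\|\lesssim s^{-2}$ for either half. Apply (12) with
$$z_i=T\sigma(v_i)=Tv_i+mc\,Th_i,\qquad\nu=mc\lambda,$$
where $\sigma$ is taken in $X_\rho$. Then $M\le1$ and $qz_i=qTv_i+mc\,q\varepsilon_i$. By (7) and Lemma 5(d),
$$\|W\|=\Big\|T\Big(\sum_Sr_iv_i\Big)+mc\sum_Sr_i\varepsilon_i\Big\|\le3\sqrt s+m\sum_S\|\varepsilon_i\|.$$
Dividing (12) by $m$, we obtain
$$\big|c\lambda-c'\operatorname{Av}_{i\in S}\langle Dv_i,v_i\rangle\big|\lesssim m^{-3/4}+(\sqrt s+m)\operatorname{Av}_{i\in S}\|\varepsilon_i\|.$$
Averaging over all $S$ proves (11).

*Step 3: comparison of the two halves.* Let $t=\operatorname{tr}D/n_k$. For the lower half, (11) reads $|\lambda_k-t|\lesssim m^{-3/4}$. For the upper half, (11), (4) and (3) give
$$|\rho\lambda_{k+1}-\rho't|\lesssim m^{-3/4}+m/n_k\lesssim m^{-3/4}.$$
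The proposition follows. ∎

### The limiting scalar

Put $\theta=\rho'/\rho\in[\frac12,2]$ and $\alpha_k(T)=\theta^{-k}\lambda_k(T)$. Proposition 10 gives
$$|\alpha_{k+1}(T)-\alpha_k(T)|\lesssim2^km_k^{-3/4}\|T\|.$$
Since $m_k=2^{16^k}$, we have $\sup_k|\alpha_k(T)|\lesssim\|T\|$, and the limit
$$\Lambda(T)=\lim_k\alpha_k(T)$$
exists.

Condition (9) determines $\lambda_k(T)$ up to $O(s_k^{-2}\|T\|)$, and $2^ks_k^{-2}\to0$. Therefore $\Lambda(T)$ is independent of the choices made, and $\Lambda$ is linear. Summing the differences from $k$ onwards and using (9), we get an absolute constant $C$ such that, for every $k$,
$$|\Lambda(T)|\le\theta^{-k}\Big(\operatorname{Av}_i\|Te_{k,i}\|^2\Big)^{1/2}+C\,2^km_k^{-3/4}\|T\|.\tag{14}$$

**Lemma 11.** *We have $\Lambda(T)=0$ in each of the following cases:*

(a) $\theta>1$;

(b) $\theta=1$ *and $T$ is compact;*

(c) $T\in\mathcal P(X_\rho,X_{\rho'})$.

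*Proof.* For (a), let $k\to\infty$ in (14). For (b), the vectors $e_{k,i}$ form an orthonormal family in $H$, so compactness gives $\max_i\|Te_{k,i}\|\to0$. Again let $k\to\infty$ in (14).

For (c), first let $T$ have finite rank. Bessel's inequality gives $\sum_{k,i}\|Te_{k,i}\|^2<\infty$. The first term in (14) is then $O(2^kn_k^{-1/2})$, so $\Lambda(T)=0$.

Now let $F_j\to T$ pointwise, where $(F_j)$ is a bounded sequence of finite-rank operators. Then $\Lambda(T)=\Lambda(T-F_j)$. Apply (14) to $T-F_j$, let $j\to\infty$, and then let $k\to\infty$. ∎

### The operators $J_{\rho',\rho}$

Write $\sigma'$ for the map $\sigma$ of $X_{\rho'}$. Define a linear map $J$ on $X^{00}$ to be multiplication by $\theta^k$ on $H_k$ and on the domain of every link of level $k$. Then
$$J\sigma(x)=\sigma'(Jx)\qquad(x\in G^0).\tag{15}$$
For marks and lower halves of bridges, this follows from homogeneity. For upper halves, it also uses $\theta^{k+1}\rho=\theta^k\rho'$.

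Suppose $\theta\le1$. Then $J$ extends to a contraction on $H$. By (6) and (15), it extends to a contraction $J_{\rho',\rho}:X_\rho\to X_{\rho'}$. Clearly $J_{\rho,\rho}$ is the identity, and the composition rule of Theorem 3 holds. Since $Je_{k,i}=\theta^ke_{k,i}$,
$$\Lambda(J_{\rho',\rho})=1.\tag{16}$$

Suppose $\theta<1$. The unit ball of $X_\rho$ is the closed convex hull of the vectors $h$ and $\sigma(x)$ with $|h|,|x|\le1$. Split $h$ and $x$ into their parts of level at most $k$ and of level greater than $k$. This shows that $Jh$ and $\sigma'(Jx)$ lie within $\theta^k$ of the unit ball of a finite-dimensional subspace that depends only on $k$. Hence $J_{\rho',\rho}$ is compact. This proves part 1 of Theorem 3.

## 7. Truncation at a bridge

**Proposition 12.** *If $T\in\mathcal L(X_\rho,X_{\rho'})$ and $\Lambda(T)=0$, then $T\in\mathcal P(X_\rho,X_{\rho'})$.*

*Proof.* Assume $\|T\|=1$. Fix a large $k$, let $a$ be the bridge of level $k$, and write $m=m_k$, $s=s_k$ and $n=n_k$. On $X^{00}$, define
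$$U=T-\alpha_kJ,\qquad\text{where }\alpha_k=\alpha_k(T).$$

We have $|\alpha_k|\theta^j\lesssim1$ for all levels $j\le k$. For $\theta\le1$ this follows from $|\alpha_k|\lesssim1$. For $\theta>1$ it follows from $|\alpha_k|\theta^j\le|\lambda_k|$. Using (15), we get
$$\|Uh\|\lesssim|h|,\qquad\|U\sigma(x)\|\lesssim|x|\tag{17}$$
whenever $h\in H_{\le k}:=\bigoplus_{j\le k}H_j$ and $x$ is supported on links of level at most $k$.

Since $Ue_{k,i}=Te_{k,i}-\lambda_ke_{k,i}$, (9) and Markov's inequality show that the exceptional set
$$S=\{i\in\Pi_k:\|Ue_{k,i}\|>1/s\}$$
satisfies $\#S\lesssim n/s^2$. For large $k$, therefore, $\#S\le n/s$.

Define a linear map $R:X^0\to X^{00}$ of finite rank as follows.

- On $H$, it is the orthogonal projection onto $H_{\le k}$.
- On $G_b$, it is the identity if $b\ne a$ has level at most $k$.
- On $G_b$, it is zero if $b$ has level greater than $k$.
- On $G_a=\ell_2(\Pi_k)$, it is the coordinate projection onto $S$.

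Put $F_k=UR$. We claim that $\|F_k\|\lesssim1$. By (17), $\|F_kh\|\lesssim|h|$ for all $h\in H$. By (6), it remains to prove $\|F_k\sigma(x)\|\lesssim|x|$ for $x\in G^0$.

Decompose $x$ orthogonally as
$$x=x^-+x^++x'+x''.$$
Here $x^-$ is the part on links $b\ne a$ of level at most $k$, and $x^+$ is the part on links of higher level. The vectors $x'$ and $x''$ are the parts of $x_a$ on $S$ and off $S$. By (5), $\sigma(x)$ differs from $\sigma(x^-)+\sigma(x^+)+\sigma(x')+\sigma(x'')$ by a vector in $H$ of norm at most $2|x|$. So it suffices to treat the four parts separately.

*The part $x^-$.* We have $\Omega x^-\in H_{\le k}$. Thus $R\sigma(x^-)=\sigma(x^-)$, and (17) applies.

*The part $x^+$.* We have $\Omega x^+\perp H_{\le k}$. Thus $R\sigma(x^+)=0$.

*The part $x'$.* All coordinates of $w_j$ have modulus $n^{-1/2}$, so
$$|\langle x',w_j\rangle|\le(\#S/n)^{1/2}|x'|\le s^{-1/2}|x'|.$$
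The upper half of the bridge therefore contributes nothing to $\Omega x'$, and $\Omega x'\in H_k$. Thus $R\sigma(x')=\sigma(x')$, and (17) applies.

*The part $x''$.* Assume $x''\ne0$. The map $R$ annihilates both $x''$ and the contribution of the upper half of the bridge. Hence
$$R\sigma(x'')=\sum_{i\notin S}\psi\big(x_i''/|x''|\big)\,x_i''\,e_{k,i}.$$
A nonzero term requires $|x_i''|>s^{-1/2}|x''|$, so there are at most $s$ such terms. The absolute values of the coefficients therefore sum to at most $m\sqrt s\,|x''|$. By the definition of $S$,
$$\|F_k\sigma(x'')\|\le\frac{m\sqrt s}{s}\,|x''|\le|x''|.$$

This proves the claim. The maps $F_k$ thus extend to a bounded sequence of finite-rank operators from $X_\rho$ to $X_{\rho'}$.

For fixed $z\in X^{00}$, we have $Rz=z$ for all large $k$. Then
$$F_kz=Tz-\alpha_kJz\longrightarrow Tz,$$
because $\alpha_k\to\Lambda(T)=0$. By density and the uniform bound, $F_k\to T$ pointwise on $X_\rho$. ∎

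**End of the proof of Theorem 3.** Lemma 11(c) and Proposition 12 give
$$\ker\Lambda=\mathcal P(X_\rho,X_{\rho'}).$$
Part 2 now follows from (16), part 3 from Lemma 11(a), and part 4 from Lemma 11(b). Part 1 was proved in Section 6. ∎
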